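\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathfrak{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\St}{\mathrm{St}}

\title{Global well posedness for the KP-I equation in the critical space\\ and scattering with small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the KP-I equation on $\R^2$ is globally well posed, for data of any size, in the scale invariant space $\dot H^{-1/2,0}$. Small solutions depend analytically on their data, uniformly in time, and they scatter. No spatial decay is assumed. The proof rests on global smoothing and Strichartz estimates for the non-elliptic Schr\"odinger group with a critical potential. These estimates control the dressing transformation around an arbitrary background.
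\end{abstract}

\section{Introduction}

The subject of this paper is the Kadomtsev--Petviashvili I equation (KP-I)
\begin{equation}\label{KP}
u_t+u_{xxx}+6uu_x=3\partial_x^{-1}u_{yy},\qquad u(0)=u_0,
\end{equation}
where $u$ is a real function of $(t,x,y)\in\R\times\R^2$. The equation is invariant under the scaling $\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ and the Galilean transformation $u(t,x+cy+3c^2t,y+6ct)$. Both preserve the norm of
\begin{equation}
X=\dot H^{-1/2,0}(\R^2),\qquad \|u\|_X=\big\||D_x|^{-1/2}u\big\|_{L^2(\R^2)} .
\end{equation}
For KP-II, which has the opposite sign on the right of \eqref{KP}, Bourgain \cite{Bo} proved global well posedness in $L^2$. Hadac, Herr and Koch \cite{HHK} then obtained global solutions and scattering for small data in $X$. KP-I has nontrivial three-wave resonances, and much less is known. The existing results come from three sources.

The first is the energy method, combined with dispersive estimates on short time intervals. Molinet, Saut and Tzvetkov \cite{MST1} showed that the solution map is not $C^2$ in any of the spaces $H^{s_1,s_2}$, which rules out iteration there (see also \cite{KTz}). Global regular solutions were constructed in \cite{MST2,Ke}, and Ionescu, Kenig and Tataru \cite{IKT} proved global well posedness in the energy space. Local well posedness holds in $H^{1,0}$ by Guo, Peng and Wang \cite{GPW}, and in $H^{s,0}$ for $s>1/2$ by Guo and Molinet \cite{GM}. This is still a full derivative above scaling.

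The second is the use of spatial weights. They restore the iteration for small data \cite{CIKS}. They also lead to decay and asymptotics of small solutions, see Hayashi and Naumkin \cite{HN} and Harrop-Griffiths, Ifrim and Tataru \cite{HIT}.

The third is inverse scattering for the operator $i\partial_y+\partial_x^2+u$, see Manakov \cite{Ma}, Zhou \cite{Zh}, Fokas and Sung \cite{FS}, and Donmazov, Liu and Perry \cite{DLP}. Hilbert--Schmidt scattering data already appear in this theory, but it requires integrability and decay assumptions on $u_0$. To our knowledge, no well posedness result in $X$ was available, even locally in time and for small data, and scattering was known only under decay assumptions.

\subsection{Main results}

Let
\begin{equation}
\N=\{u\in X:\ u,\ \partial_x^{-1}u_y\in H^\infty(\R^2)\}.
\end{equation}
This is a dense subspace of $X$. Data in $\N$ have global classical solutions, which stay in $\N$ (Lemma \ref{smooth}).

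\begin{thm}\label{main}
For every $T>0$, the solution map of \eqref{KP} on $\N$ has a unique continuous extension
\[
X\to C([-T,T];X),\qquad u_0\mapsto (t\mapsto\Phi_tu_0).
\]
The maps $\Phi_t$, $t\in\R$, form a group of homeomorphisms of $X$. They also act continuously on $X\cap L^2$. For data in that space, $\Phi_tu_0$ belongs to $C(\R;X\cap L^2)$, conserves the $L^2$ norm, and solves \eqref{KP} in the sense of distributions.
\end{thm}

We write $S(t)=e^{it\omega(D)}$, with $\omega(\xi,\eta)=\xi^3+3\eta^2/\xi$, for the linear KP-I group.

\begin{thm}\label{small}
There is $\delta>0$ such that the following hold on the ball $\{\|u_0\|_X<\delta\}$.

{\rm (i)} We have $\sup_t\|\Phi_tu_0\|_X\le 2\|u_0\|_X$, and the solution map is real analytic with values in $C_b(\R;X)$.

{\rm (ii)} There are $u_\pm\in X$ such that $\|\Phi_tu_0-S(t)u_\pm\|_X\to0$ as $t\to\pm\infty$. The maps $u_0\mapsto u_\pm$ are bi-Lipschitz, and their ranges contain a neighbourhood of $0$.
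\end{thm}

Part of the proof resembles an argument of Wang \cite{Wa} on elliptic and non-elliptic derivative Schr\"odinger equations. There the derivative in the nonlinearity is recovered by the smoothing effect of \cite{KPV}, and all other factors are placed in maximal function and Strichartz norms which are \emph{global} in time. No decay of the data is then needed, and the signature of the operator plays no role. Our estimates are also global, with $y$, not $t$, as the evolution variable.

Let $u$ solve \eqref{KP}, and let $K(t,y)$ be an operator on $L^2(\R)$ transported by the Lax pair of $u$. Its kernel solves a non-elliptic Schr\"odinger equation,
\begin{equation}\label{hyp}
iK_y+K_{xx}-K_{zz}+\big(u(x,y)-u(z,y)\big)K=0,
\end{equation}
and its Hilbert--Schmidt norm does not depend on $(t,y)$. The dressing method of Zakharov and Shabat \cite{ZS} produces a second solution $u+2\partial_x\varrho$, where
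\begin{equation}\label{expand}
\varrho=\partial_x\log\det(1+1_{(-\infty,x)}K)=K(x,x)-\int_{-\infty}^xK(x,z)K(z,x)\,dz+\cdots .
\end{equation}
To stay in $X$ we need half a derivative of $\varrho$ in $L^2$, over the whole $y$-axis. For $u=0$ the global smoothing effect gives exactly
\[
\big\||D_x|^{1/2}K(y;x,x)\big\|_{L^2_{x,y}}=2^{-1/2}\|K(0)\|_{L^2_{x,z}} .
\]
In the higher terms of \eqref{expand} the half derivative falls either on the two outer factors or on a cutoff. The first case is again a smoothing estimate. In the second, Hardy's inequality reduces everything to global Strichartz norms (Lemma \ref{key}). The same bound controls the second Duhamel iterate of \eqref{hyp}, and this gives all the estimates for every potential $u\in X$.

Finally we show that dressing can produce any small perturbation outside a bounded range of frequencies. Hence every element of $X$ is a dressing of an element of $\N$, and the evolution of the latter is known from \cite{IKT}.

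\subsection{Remarks on main results}

The space $X$ imposes a condition at $\xi=0$. It contains all Schwartz functions with zero mean in $x$, but it does not contain $L^2$, and we do not prove well posedness in $L^2$ alone. This condition is also the reason why Theorem \ref{small} is consistent with \cite{MST1,KTz}: the examples there use very low frequencies, which have a large $X$ norm.

For general data in $X$, solutions are understood as limits of classical solutions, as in Killip and Visan \cite{KV}. We make no claim of unconditional uniqueness. The proof uses integrability and does not cover perturbations of \eqref{KP}.

Smallness cannot be removed from Theorem \ref{small}(ii). The lump $2\partial_x^2\log\big((x-3t)^2+y^2+1\big)$ is a travelling wave of finite energy which lies in $X$ and does not scatter.

The smoothing identity above goes back to Linares and Ponce \cite{LP}. For rank one kernels it is the bilinear identity of Ozawa and Tsutsumi \cite{OT}. Hadama \cite{Ha1,Ha2} used the latter to construct Schr\"odinger propagators with rough potentials, and to prove bilinear estimates for them, for subcritical and critical nonlocal NLS. Proposition \ref{linear} is a result of the same kind. We need Hilbert--Schmidt bounds and holomorphic dependence for large potentials, so we give an independent proof. It passes from two iterated integrals to the full series by the rough path argument of Lyons \cite{Ly} and Davie \cite{Da}. The plan of estimating a nonlinear Fourier transform in the critical space was carried out for the Davey--Stewartson II equation by Nachman, Regev and Tataru \cite{NRT}.

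\subsection{Notations}

The unitary Fourier transform in $x$ is written $\hat u(\xi,y)$, and $D=-i\partial_x$. We put $U(y)=e^{iy\partial_x^2}$ and $\tau_\varepsilon f=f(\cdot-\varepsilon)$. The operator $P_x$ is multiplication by $1_{(-\infty,x)}$, and $Q_\Lambda=1_{[-\Lambda,\Lambda]}(D)$.

The Hilbert--Schmidt class on $L^2(\R)$ is $\HS$, and $\HS_s$ is its self-adjoint part. Operators are identified with their kernels. For an operator, $\|K\|$ always means the Hilbert--Schmidt norm and $\|K\|_{\op}$ the operator norm. The kernel of $f\otimes g$ is $f(x)g(z)$. For $K$ of finite rank, $\rho[K](x)=K(x,x)\in L^1(\R)$.

We use the following consequence of Cauchy's estimates. Consider a map defined on the intersection of an open set with a dense subspace of a complex Banach space. If it is holomorphic on complex lines and bounded near each point of the open set, then it is locally Lipschitz and extends holomorphically to the open set. We call this the \emph{extension principle}.

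\subsection{Function spaces}

The space $X$ consists of real distributions, and $X_{\mathbb C}$ is its complexification. We put $X_0=X_{\mathbb C}\cap L^1_{\rm loc}(\R_y;L^\infty_x)$. The dual norm is
\[
\|g\|_Y^2=\|\partial_xg\|_X^2=\frac1{2\pi}\iiint\frac{|g(x,y)-g(x',y)|^2}{|x-x'|^2}\,dx\,dx'\,dy .
\]
For a family of kernels $K(y;x,z)$ let
\[
\|K\|_{\St}=\|K\|_{L^4_{y,x,z}}+\|K\|_{L^8_yL^4_xL^2_z}+\|K\|_{L^8_yL^4_zL^2_x}.
\]
The norm of $H^{s,0}$ is $\|\langle D\rangle^su\|_{L^2}$, and $H^{\infty,0}=\bigcap_sH^{s,0}$. The energy spaces are given by $\|u\|_{E^\sigma}=\|u\|_{H^{\sigma,0}}+\|\partial_x^{-1}u_y\|_{H^{\sigma-1,0}}$, and $E^\infty=\bigcap_\sigma E^\sigma$.

Let $Z_\Lambda$ be the closed subspace of $X$ whose elements have Fourier support in
\[
\{(\xi,\eta):\ |\xi|+|\eta/\xi|\le2\Lambda\}.
\]
Then $Z_\Lambda\subset\N$, and on $Z_\Lambda$ the norm of $X$ dominates that of $E^1$. The union of the $Z_\Lambda$ is dense in $X$ and in $X\cap L^2$.

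Section \ref{S2} contains the estimates for \eqref{hyp}. The dressing map is studied in Section \ref{S3}. Theorems \ref{main} and \ref{small} are proved in Sections \ref{S4} and \ref{S5}.

\section{Global estimates for the non-elliptic Schr\"odinger group}\label{S2}

For $V\in X_0$, let $U_V(y)$ be the propagator of $i\psi_y+\psi_{xx}+V\psi=0$ with $U_V(0)=1$. We write
\[
F^V(y)=U_V(y)FU_V(y)^{-1},\qquad \widetilde V(y)=U(-y)V(\cdot,y)U(y).
\]
Thus $F^V$ solves \eqref{hyp} with potential $V$, and $F^0$ is a free solution.

\subsection{Free version}

\begin{lem}\label{smoothing}
The map $V\mapsto T_V=\int\widetilde V(y)\,dy$ extends to a bijection $X_{\mathbb C}\to\HS$, and
\begin{equation}\label{iso}
\|T_V\|=2^{-1/2}\|V\|_X,\qquad \|\rho[F^0]\|_Y=2^{-1/2}\|F\|\quad(F\text{ of finite rank}).
\end{equation}
If $V_\pm$ are the parts of $V$ with $\pm\xi>0$, then
\begin{equation}\label{retarded}
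\Big(\int_{-\infty}^y\widetilde V(y')\,dy'\Big)^0(y;x,z)=1_{z<x}\,T_{V_+}^0(y;x,z)+1_{z>x}\,T_{V_-}^0(y;x,z).
\end{equation}
\end{lem}

\begin{proof}
The kernel of $U(s)e^{i\xi x}U(-s)$ is $e^{i\xi(x+z)/2}\delta(x-z-2s\xi)$. Therefore
\begin{equation}\label{kernel}
T_V^0(y;x,z)=\frac1{\sqrt{2\pi}}\int \hat V\Big(\xi,\,y-\frac{x-z}{2\xi}\Big)e^{i\xi(x+z)/2}\frac{d\xi}{2|\xi|}.
\end{equation}
Plancherel's identity in $(x+z)/2$ and a change of variable in $x-z$ give the first identity in \eqref{iso} and the surjectivity. The second follows by duality, since $\tr(T_VF)=\iint V\rho[F^0]$. Restricting $V$ to $(-\infty,y)$ restricts the integral \eqref{kernel} to $(x-z)\xi>0$, which is \eqref{retarded}.
\end{proof}

The next lemma is a standard transference principle \cite{CK,KT}.

\begin{lem}\label{str}
Let $m:\R\to[0,1]$ be continuous and nondecreasing. If $\|F(y)\|\le1$ and $\|F(y)-F(y')\|^2\le|m(y)-m(y')|$, then $\|U(y)F(y)U(-y)\|_{\St}\lesssim1$.
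\end{lem}

\begin{proof}
Suppose first that $F$ is constant. The $L^4_{y,x,z}$ bound is the Strichartz estimate for $e^{iy(\partial_x^2-\partial_z^2)}$, see \cite{KeTa}. For an orthonormal basis $(e_j)$ we have $\|F^0(y;x,\cdot)\|_{L^2}^2=\sum_j|U(y)Fe_j(x)|^2$. So the second norm is bounded by Minkowski's inequality and the one-dimensional $L^8_yL^4_x$ estimate. The third is symmetric.

In general, let $F_n$ be obtained by freezing $F$ on each interval where $[2^nm]$ is constant. Then $F_{n+1}-F_n$ has $O(2^n)$ steps, each of norm $O(2^{-n/2})$. All exponents in $y$ are at least $4$, so its contribution is $O(2^{n/4-n/2})$. This is summable.
\end{proof}

Given two families $K_1(y),K_2(y)\in\HS$, let $p_x=K_1(y;x,\cdot)$ and $q_x=K_2(y;\cdot,x)$. Define
\[
\beta(K_1,K_2)^2=\iiint\frac{\|q_x\otimes p_x-q_{x'}\otimes p_{x'}\|^2}{|x-x'|^2}\,dx\,dx'\,dy .
\]
This quantity is controlled by the smoothing effect.

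\begin{lem}\label{beta}
Let $A(y)$ be invertible operators with $\|A(y)^{\pm1}\|_{\op}\le M$. Suppose that $\|\rho[AFA^{-1}]\|_Y\le M\|F\|$ for all $F$ of rank one. Then
\[
\beta(AF_1A^{-1},AF_2A^{-1})\lesssim M^3\|F_1\|\|F_2\|,\qquad F_1,F_2\in\HS .
\]
\end{lem}

\begin{proof}
Take singular value decompositions $F_1=\sum_k\mu_k\,e_k\otimes\bar f_k$ and $F_2=\sum_j\nu_j\,e_j'\otimes\bar f_j'$. Then
\[
q_x\otimes p_x=A\Big(\sum_{j,k}\nu_j\mu_k\,\rho_{jk}(x)\;e_j'\otimes\bar f_k\Big)A^{-1},\qquad \rho_{jk}=\rho[A(e_k\otimes\bar f'_j)A^{-1}].
\]
The operators $e_j'\otimes\bar f_k$ are orthonormal in $\HS$. Hence $\beta^2\lesssim M^4\sum_{j,k}\nu_j^2\mu_k^2\|\rho_{jk}\|_Y^2$.
\end{proof}

We come to the main estimate.

\begin{lem}\label{key}
Let $K_1(y),K_2(y),K(y)\in\HS$, with $\|K(y)\|_{\op}\le3/4$. Put $R_x=P_x(1+KP_x)^{-1}$ and $g(x,y)=\int p_x\,(R_xq_x)\,dz$. Then
\begin{equation}\label{keyest}
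\|g\|_Y\lesssim\beta(K_1,K_2)+\|K_1\|_{\St}\|K_2\|_{\St}\,(1+\|K\|_{\St})^2 .
\end{equation}
\end{lem}

\begin{proof}
Fix $y$ and $x'<x$. Regarding $p_x$ as a row and $q_x$ as a column, we write
\[
g(x)-g(x')=\tr\big(R_{x'}(q_x\otimes p_x-q_{x'}\otimes p_{x'})\big)+p_x(R_x-R_{x'})q_x=:I+II .
\]
We have $\|R_{x'}\|_{\op}\le4$. The operator $q_x\otimes p_x-q_{x'}\otimes p_{x'}$ has rank at most two, so its trace norm is at most $\sqrt2$ times its Hilbert--Schmidt norm. Thus $I$ contributes $O(\beta(K_1,K_2))$.

Since also $R_x=(1+P_xK)^{-1}P_x$, we have
\[
R_x-R_{x'}=(1+P_xK)^{-1}(P_x-P_{x'})(1+KP_{x'})^{-1}.
\]
Moreover $(1+P_xK)^{-1}=1-R_xK$ and $(1+KP_{x'})^{-1}=1-KR_{x'}$. It follows that $|II|\le\int_{x'}^xH(x,z)\,dz$, where
\[
H(x,z)=\big(|K_1(x,z)|+4\|p_x\|_{L^2}\|K(\cdot,z)\|_{L^2}\big)\big(|K_2(z,x)|+4\|q_x\|_{L^2}\|K(z,\cdot)\|_{L^2}\big).
\]
The function $H$ does not depend on $x'$, so Hardy's inequality gives
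\[
\int_{-\infty}^x\frac{|II|^2}{(x-x')^2}\,dx'\le4\int H(x,z)^2\,dz .
\]
By H\"older's inequality, the two factors of $H$ are bounded in $L^4_{y,x,z}$ by $C\|K_i\|_{\St}(1+\|K\|_{\St})$, $i=1,2$. This proves \eqref{keyest}.
\end{proof}

\begin{lem}\label{second}
For $V,W\in X_0$ with compact support in $y$,
\[
\Big\|\iint_{y'<y}\widetilde W(y)\widetilde V(y')\,dy'\,dy\Big\|\lesssim\|W\|_X\|V\|_X .
\]
\end{lem}

\begin{proof}
Multiply by $F\in\HS$ and take the trace. By \eqref{retarded} the result is $\iint W(g_++g_-)$, where
\[
g_\pm(x,y)=\int_{\pm(x-z)>0}T_{V_\pm}^0(y;x,z)\,F^0(y;z,x)\,dz .
\]
Lemma \ref{key} with $K=0$, together with Lemmas \ref{smoothing}--\ref{beta}, gives $\|g_+\|_Y\lesssim\|V\|_X\|F\|$. The bound for $g_-$ follows by reflection.
\end{proof}

\subsection{Version with a critical potential}

Let $\Omega_V(y,y')=U(-y)U_V(y)U_V(y')^{-1}U(y')$. It solves $\partial_y\Omega_V=i\widetilde V\Omega_V$ with $\Omega_V(y',y')=1$. For $W\in X_0$ with compact support in $y$, put
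\[
\T_VW=\int U_V(y)^{-1}W(y)U_V(y)\,dy .
\]

\begin{prop}\label{linear}
Let $V\in X_0$ with $\|V\|_X\le R$, and let $F$ have finite rank. If $J$ is the interval with endpoints $y,y'$, then
\begin{gather}
\|\Omega_V(y,y')-1\|\le C_R\|1_JV\|_X,\label{omega}\\
\|\T_VW\|\le C_R\|W\|_X,\label{TV}\\
\|\rho[F^V]\|_Y+\|F^V\|_{\St}\le C_R\|F\|,\qquad\beta(F^V,F^V)\le C_R\|F\|^2.\label{FV}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1. Proof of \eqref{omega}.} Since $\Omega_V(y',y)=\Omega_{\bar V}(y,y')^*$, we may assume $y'<y$. For a compact interval $J$ let $m(J)=\|1_JV\|_X^2$ and
\[
\Xi(J)=1+i\int_J\widetilde V(s)\,ds-\iint_{s'<s,\ s,s'\in J}\widetilde V(s)\widetilde V(s')\,ds'\,ds .
\]
By Lemmas \ref{smoothing} and \ref{second}, the two integrals are $O(m^{1/2})$ and $O(m)$ in $\HS$, where $m=m(J)$. Split $J$ into consecutive intervals $J_1<J_2$ with $m(J_1)=m(J_2)$. The terms of degree at most two in $\Xi(J_2)\Xi(J_1)-\Xi(J)$ cancel, so
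\[
\|\Xi(J_2)\Xi(J_1)-\Xi(J)\|\le C_0m^{3/2}\qquad(m\le1).
\]
Put $\Xi_0=\Xi$ and $\Xi_{n+1}(J)=\Xi_n(J_2)\Xi_n(J_1)$. We claim that, with $A=10C_0$ and for $m$ below an absolute constant,
\[
\|\Xi_n(J)-\Xi(J)\|\le Am^{3/2}\qquad\text{for all }n .
\]
Indeed, if this holds for $n$, then the error for $n+1$ is at most
\[
C_0m^{3/2}+2A(m/2)^{3/2}(1+Cm^{1/2})+A^2m^3\le Am^{3/2},
\]
because $1/10+2^{-1/2}<1$.

Let $\nu(J)=\int_J\|V\|_{L^\infty_x}dy$. The Dyson series shows that $\|\Xi_n(J)-\Omega_V(y,y')\|_{\op}$ is at most $Ce^{\nu(J)}\sum\nu(J')^3$, where $J'$ runs over the $2^n$ subintervals. The measure $\nu$ is absolutely continuous with respect to $m$, so this tends to $0$. By Fatou's lemma, \eqref{omega} holds when $m(J)$ is small. A general interval is a union of $O(1+R^2)$ such intervals, and we multiply the propagators.

\emph{Step 2. Proof of \eqref{TV}.} Let $W$ be supported in $[y',y]$. The function $\zeta\mapsto\Omega_{V+\zeta W}(y,y')-1$ is entire with values in $\HS$. Its derivative at $0$ equals
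\[
i\,\Omega_V(y,0)\,(\T_VW)\,\Omega_V(0,y').
\]
Now apply \eqref{omega} and Cauchy's estimate on $|\zeta|=\|W\|_X^{-1}$.

\emph{Step 3. Proof of \eqref{FV}.} The bound for $\rho[F^V]$ is dual to \eqref{TV}, because $\tr(F\,\T_VW)=\iint W\rho[F^V]$. The Strichartz bound follows from \eqref{omega} and Lemma \ref{str}, applied to $\Omega_V(y,0)F\Omega_V(0,y)$. The last bound follows from Lemma \ref{beta}.
\end{proof}

By the extension principle, $V\mapsto U_V(y)^{\pm1}$ and $V\mapsto\T_V$ extend holomorphically to $X_{\mathbb C}$, in the operator norms. On bounded sets, all derivatives of $U_V(y)^{\pm1}$ with respect to $V$ are bounded uniformly in $y$. For real $V$, the operator $U_V(y)$ is unitary.

\section{The dressing map}\label{S3}

\subsection{Boundedness and analyticity}

The set
\[
\mathcal O=\{(V,F)\in X_{\mathbb C}\times\HS:\ \sup_y\|F^V(y)\|_{\op}<3/4\}
\]
is open and contains $X\times\{\|F\|\le1/2\}$. For $(V,F)\in\mathcal O$ with $V\in X_0$ and $F$ of finite rank, we define
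\begin{equation}\label{Jdef}
\J(V,F)=V+2\partial_x\varrho,\qquad \varrho(x,y)=\big[K(1+P_xK)^{-1}\big](x,x),\quad K=F^V(y).
\end{equation}
We also put $\LL_VF=2\partial_x\rho[F^V]$.

Suppose that $V$ is real and $F=\sum_{j=1}^nc_jf_j\otimes\bar f_j$, with $c_j$ real and $f_j$ orthonormal. Let $\psi_j=U_V(y)f_j$, $\mathsf c=\operatorname{diag}(c_j)$ and $\Gamma_{jk}=\int_{-\infty}^x\bar\psi_j\psi_k$. Then $0\le\Gamma\le1$, and
\begin{equation}\label{finite}
\varrho=\sum_{j,k}M_{jk}\psi_j\bar\psi_k=\partial_x\log\det(1+\mathsf c\Gamma),\qquad M=(1+\mathsf c\Gamma)^{-1}\mathsf c=M^* .
\end{equation}

\begin{prop}\label{dress}
The map $\J$ extends to a holomorphic map $\mathcal O\to X_{\mathbb C}$, which is real valued for $V\in X$ and $F\in\HS_s$. For $\|V\|_X,\|F\|\le R$,
\begin{equation}\label{quadr}
\|\J(V,F)-V-\LL_VF\|_X\le C_R\|F\|^2 .
\end{equation}
Moreover,
\begin{equation}\label{equiv}
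\tau_\varepsilon\J(V,F)=\J(\tau_\varepsilon V,\tau_\varepsilon F\tau_{-\varepsilon}).
\end{equation}
\end{prop}

\begin{proof}
We have $K(1+P_xK)^{-1}=K-KR_xK$. Hence $\varrho=\rho[K]-g$, where $g$ is the function of Lemma \ref{key} with $K_1=K_2=K$. So \eqref{quadr} follows from \eqref{keyest} and \eqref{FV}. On complex lines, $\varrho$ is holomorphic with values in $L^1_{\rm loc}$ and locally bounded in $Y$. It is therefore holomorphic with values in $Y$, and the extension principle applies. Reality and \eqref{equiv} are clear from \eqref{finite} and \eqref{Jdef}, and they extend by density.
\end{proof}

For $V\in X$ we regard $\LL_V$ as a map $\HS_s\to X$. Its adjoint is
\begin{equation}\label{adj}
\LL_V^*w=\T_V(-2\partial_x|D|^{-1}w).
\end{equation}
By Lemma \ref{smoothing}, $2^{-1/2}\LL_0$ is unitary.

\subsection{A lower bound at high frequencies}

\begin{prop}\label{lower}
For every $V\in X$ there is $\Lambda$ such that $\|\LL_V^*w\|\ge\|w\|_X$ for all $w\in X$ orthogonal to $Z_\Lambda$.
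\end{prop}

\begin{proof}
The operator $\partial_x|D|^{-1}$ is unitary on $X$ and preserves $Z_\Lambda$. By \eqref{adj} and \eqref{iso}, it is enough to show that
\begin{equation}\label{goal}
\lim_{\Lambda\to\infty}\ \inf\{\|\T_VW\|:\ W\in X,\ W\perp Z_\Lambda,\ \|T_W\|=1\}\ \ge\ 1 .
\end{equation}
The left side is continuous in $V$. We may thus assume that $V$ is bounded and supported in $|y|\le L$. Below, $W$ is as in \eqref{goal}, and $o(1)$ refers to $\Lambda\to\infty$, uniformly in $W$. For an interval $J$ we write $T_J=T_{1_JW}$. These operators are self-adjoint, and they are orthogonal in $\HS$ for disjoint intervals.

\emph{Step 1. For fixed $J$ and $r$, we have $\|Q_rT_JQ_r\|=o(1)$.}
The kernel of $T_W$ in Fourier variables $(k,k')$ is the full Fourier transform of $W$ at
\begin{equation}\label{coord}
\xi=k-k',\qquad\eta=k'^2-k^2 .
\end{equation}
Put $\sigma=(k+k')/2$. The condition $W\perp Z_\Lambda$ says that this kernel vanishes for $|\sigma|+|\xi|/2\le\Lambda$. For fixed $\xi$, passing from $T_W$ to $T_J$ is a convolution in $\sigma$, with kernel $O(|\sigma-\sigma'|^{-1})$ off the diagonal. For $|k|,|k'|\le r$ only $|\sigma|\le r$ and $|\sigma'|\ge\Lambda-r$ occur. The Cauchy--Schwarz inequality gives the bound $C(r/\Lambda)^{1/2}$ for $\Lambda\ge4r$.

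\emph{Step 2. If $J,J'$ are at positive distance and $B\in\HS$, then}
\begin{equation}\label{cross}
\langle T_J,(1+B)T_{J'}(1+B)^*\rangle=o(1).
\end{equation}
Given $\varepsilon>0$, choose $r$ with $\|B-Q_rBQ_r\|\le\varepsilon$. By Step 1, $BT_{J'}B^*=O(\varepsilon)+o(1)$ in $\HS$. The two terms linear in $B$ are complex conjugates, so it remains to consider $\langle T_J,BT_{J'}\rangle$.

Split $W=W^{\rm lo}+W^{\rm hi}$ according to $|\xi|\le R$ and $|\xi|>R$. We have $Q_rT^{\rm lo}_J=Q_rT^{\rm lo}_JQ_{r+R}=o(1)$ by Step 1, and the same holds for $J'$. Next choose
\[
B'=\iint\kappa(a,b)\,e^{ibx}\tau_a\,da\,db,\qquad\kappa\in C_c(\R^2),\qquad\|B-B'\|\le\varepsilon .
\]
Such operators are dense in $\HS$, by Plancherel's identity. For each fixed $R$ we obtain
\[
\langle T_J,BT_{J'}\rangle=\langle T_J^{\rm hi},B'T_{J'}^{\rm hi}\rangle+O(\varepsilon)+o(1).
\]
Describe a kernel by the variables $(\xi,s)$, where $s=x-z$ and $\xi$ is dual to $(x+z)/2$. By \eqref{kernel}, $T_{J'}^{\rm hi}$ is supported where $|\xi|>R$ and $y':=-s/(2\xi)\in J'$. Left multiplication by $e^{ibx}\tau_a$ translates $(\xi,s)$ by $(b,a)$. For $(a,b)\in\operatorname{supp}\kappa$ this changes $y'$ by $O((1+|y'|)/R)$. On the other hand, $\operatorname{dist}(y',J)\gtrsim1+|y'|$ for $y'\in J'$. For large $R$ the supports are therefore disjoint, and $\langle T_J^{\rm hi},B'T_{J'}^{\rm hi}\rangle=0$. This proves \eqref{cross}.

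\emph{Step 3. Conclusion.} Divide $[-L,L]$ into $N$ equal intervals and add the two outer half-lines. Call these intervals $J_0<\dots<J_{N+1}$. Let $\Omega(y)=\Omega_V(y,0)$, and let $\Omega_j$ be its value at an endpoint of $J_j$. We have $\|\partial_y\Omega\|_{\op}\le\|V\|_{L^\infty}1_{|y|\le L}$, and $\|T_J\|\le\|T_{J_j}\|$ for $J\subset J_j$. An integration by parts on each $J_j$ gives
\[
\T_VW=\int\Omega^*\widetilde W\Omega\,dy=\sum_j\Omega_j^*T_{J_j}\Omega_j+O\Big(N^{-1}\sum_j\|T_{J_j}\|\Big),
\]
and the error is $O(N^{-1/2})$. The square of the norm of the main sum is
\[
\sum_{j,l}\langle T_{J_j},A_{jl}T_{J_l}A_{jl}^*\rangle,\qquad A_{jl}=\Omega_j\Omega_l^* .
\]
The diagonal terms add up to $1$. If $|j-l|=1$, then $\|A_{jl}-1\|_{\op}=O(1/N)$, so these terms add up to $O(1/N)$. If $|j-l|\ge2$, then $A_{jl}-1\in\HS$ by \eqref{omega}, and \eqref{cross} applies. We let $\Lambda\to\infty$ and then $N\to\infty$.
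\end{proof}

\subsection{Dressing of classical solutions}

We shall use \cite[Theorem 1.1]{IKT} in the following form. \emph{For $u_0\in E^\infty$, equation \eqref{KP} has a unique solution in $C(\R;E^\infty)$. For every $T$, the solution map extends continuously from $E^1$ to $C([-T,T];E^1)$.}

\begin{lem}\label{smooth}
If $u_0\in\N$, then $u\in C(\R;X)$, and $u$ and $v:=\partial_x^{-1}u_y$ belong to $C(\R;H^\infty)$. In particular $u\in C^1(\R;H^\infty)$. If $u_{0,n}\in\N$ converge to $u_0$ in $X\cap E^1$, then the solutions converge in $C([-T,T];X\cap E^1)$.
\end{lem}

\begin{proof}
We work on a bounded time interval. By \cite{IKT}, $u,u_y\in C_tH^{\infty,0}$, so all $\partial_x^ju$ are bounded. If $p$ is real, all $\partial_x^jp$ are bounded, and
\[
w_t+w_{xxx}-3\partial_x^{-1}w_{yy}+\partial_x(pw)=f,
\]
then the usual energy estimate gives $\frac d{dt}\|w\|_{H^{N,0}}\le C\|w\|_{H^{N,0}}+\|f\|_{H^{N,0}}$.

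Suppose that $\partial_y^ju\in L^\infty_tH^{\infty,0}$ for $j\le m$, where $m\ge1$. Let $\delta_h$ be the difference quotient in $y$, and apply the estimate to $w=\delta_h\partial_y^mu$, with $p=6u(t,x,y+h)$. Then $f$ is a sum of $x$-derivatives of products of two factors. Their orders in $y$ are positive and add up to $m+1$, where $\delta_h$ counts as one. If $m\ge2$, one factor has order at most $m-1$ and is bounded with all its $x$-derivatives. If $m=1$, then $f=-6\partial_x(u_y\delta_hu)$, and we use
\[
\sup_y\|\partial_x^j\delta_hu\|_{L^2_x}^2\le2\|\partial_x^{2j}\delta_hu\|_{L^2}\|w\|_{L^2}.
\]
In both cases Gronwall's inequality bounds $w$ uniformly in $h$. By induction and interpolation, $u\in C_tH^\infty$. The function $v$ solves the linear KP-I equation with source $-6uu_y\in C_tH^\infty$, so $v\in C_tH^\infty$.

The frequencies $|\xi|\ge1$ in the norm of $X$ are controlled by $L^2$. For $|\xi|\le1$ we use Duhamel's formula, the bound $\|Q_1\partial_x(fg)\|_X\le\|f\|_{L^4}\|g\|_{L^4}$, and the embedding $E^1\subset L^4$. This gives the assertions about $X$.
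\end{proof}

Let $u$ be a solution with data in $\N$. The Lax pair of \eqref{KP} is
\begin{equation}\label{lax}
\psi_y=\mathcal A\psi:=i(\partial_x^2+u)\psi,\qquad \psi_t=\mathcal B\psi:=(-4\partial_x^3-6u\partial_x-3u_x+3iv)\psi .
\end{equation}
Indeed, since $v_x=u_y$,
\[
\mathcal A_t-\mathcal B_y+[\mathcal A,\mathcal B]=i(u_t+u_{xxx}+6uu_x-3v_y)=0 .
\]
The operator $\mathcal B$ is skew-symmetric. By the energy method, its restriction to $y=0$ generates unitary operators $\Psi_u(t)$, with $\Psi_u(0)=1$, which preserve $H^\infty(\R)$. For $f\in H^\infty(\R)$, the function
\begin{equation}\label{psi}
\psi(t,y)=U_{u(t)}(y)\Psi_u(t)f
\end{equation}
solves both equations in \eqref{lax}. This is because $(\partial_t-\mathcal B)\psi$ solves the first one and vanishes at $y=0$. For $G\in\HS_s$ we put
\[
G_u(t)=\Psi_u(t)G\Psi_u(t)^*,\qquad\text{so that}\quad\|G_u(t)\|=\|G\| .
\]

\begin{lem}\label{cont}
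Let $u_n,u$ be solutions with data in $\N$, and let $u_n(0)\to u(0)$ in $X\cap E^1$. If $G_n\to G$ in $\HS_s$, then $(G_n)_{u_n}\to G_u$ in $C([-T,T];\HS)$.
\end{lem}

\begin{proof}
It suffices to prove that $\Psi_{u_n}(t)f\to\Psi_u(t)f$ in $L^2$, uniformly for $|t|\le T$, when $f\in H^\infty$. Define $\psi_n,\psi$ by \eqref{psi}. For each $y$,
\[
\|\psi_n(t,y)-\psi(t,y)\|_{L^2_x}\le\|\psi_n(0,y)-\psi(0,y)\|_{L^2_x}+\int_{-T}^T\|(\mathcal B_n-\mathcal B)\psi\|_{L^2_x}\,ds .
\]
For $y\in[0,1]$ the integrand is at most $C(\psi)(\|u_n-u\|_{H^1_x}+\|v_n-v\|_{L^2_x})$. We average over $y\in[0,1]$ and use Lemma \ref{smooth}. We also use that $\|U_{u_n(t)}(y)-U_{u(t)}(y)\|_{\op}\to0$ uniformly in $y$ and $|t|\le T$.
\end{proof}

We recall the binary Darboux transformation, which is the finite rank case of the dressing method \cite{ZS}, \cite[Chapter 3]{MS}. \emph{Let $u,v$ be real, with $v_x=u_y$ and $u_t+u_{xxx}+6uu_x=3v_y$. Let $\psi_1,\dots,\psi_n$ solve \eqref{lax} and belong to $H^\infty(\R_x)$. Put $\Gamma_{jk}=\int_{-\infty}^x\bar\psi_j\psi_k$, and let $\mathsf c$ be a constant real diagonal matrix with $\det(1+\mathsf c\Gamma)>0$. Then $\tilde u=u+2\partial_x^2\log\det(1+\mathsf c\Gamma)$ satisfies}
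\begin{equation}\label{KPd}
(\tilde u_t+\tilde u_{xxx}+6\tilde u\tilde u_x)_x=3\tilde u_{yy}.
\end{equation}
This is a differential identity. It involves only one $t$-derivative of $u$ and $\psi_j$, and none of $v$, so the regularity given by Lemma \ref{smooth} is sufficient.

\begin{lem}\label{darboux}
Let $u,u'$ be solutions with data in $\N$. Let $G\in\HS_s$ have finite rank and range in $H^\infty$, with $\|G\|\le1/2$. Then $\tilde u(t)=\J(u(t),G_u(t))$ satisfies
\begin{equation}\label{stab}
\sup_{|t|\le T}\|\tilde u(t)-u'(t)\|_{L^2}\le C(T,u')\,\|\tilde u(0)-u'(0)\|_{L^2}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{finite} and \eqref{psi}, $\tilde u$ solves \eqref{KPd}. Differentiating \eqref{equiv} twice in $\varepsilon$ shows that $\tilde u,\tilde u_{xx}\in C_tX$. Hence $\tilde u\in C_tH^{1,0}$. In the same way, the identity $\tau_\varepsilon U_V(y)f=U_{\tau_\varepsilon V}(y)\tau_\varepsilon f$ shows that the $\psi_j$ are bounded in $H^2_x$, uniformly in $y$ and $|t|\le T$. By \eqref{finite}, $\tilde u$ is bounded.

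Thus $\partial_x(\tilde u^2)\in L^\infty_tL^2$. Taking the Fourier transform of \eqref{KPd}, we see that $\tilde u$ satisfies Duhamel's formula in $L^2$. For $w=\tilde u-u'$ we may then compute
\[
\frac d{dt}\|w\|_{L^2}^2=-6\iint w\,\partial_x(2u'w+w^2)=-6\iint u'_xw^2 ,
\]
and \eqref{stab} follows from Gronwall's inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S4}

Since $\N$ is dense in $X$, continuous extensions are unique and agree on overlaps. It is therefore enough to construct one near an arbitrary $u_*\in X$.

\emph{Step 1. Local coordinates.} Take $\Lambda$ from Proposition \ref{lower} with $V=u_*$. Let $\Pi$ be the orthogonal projection of $X$ onto $Z_\Lambda$, and $\Pi^\perp=1-\Pi$. For $a$ near $u_*$ and $h$ near $0$ in $X$, define
\[
\Theta(a,h)=\J\big(a+\Pi h,\ \LL_a^*\Pi^\perp h\big).
\]
This map is real analytic by Proposition \ref{dress}, and
\[
\Theta(u_*,0)=u_*,\qquad\partial_h\Theta(u_*,0)=\Pi+\LL_{u_*}\LL_{u_*}^*\Pi^\perp .
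\]
The derivative is triangular with respect to $X=Z_\Lambda\oplus Z_\Lambda^\perp$. Its diagonal blocks are the identity and $\Pi^\perp\LL_{u_*}\LL_{u_*}^*\Pi^\perp\ge1$, so it is invertible. The implicit function theorem gives an open neighbourhood $\mathcal U$ of $u_*$, a ball centred at $0$, and an analytic map $h(a,u_0)$ on $\mathcal U\times\mathcal U$, such that $h(a,u_0)$ is the only solution of $\Theta(a,h)=u_0$ in that ball. We may assume that $\|\LL_a^*\Pi^\perp h\|<1/2$.

Now fix $a\in\N\cap\mathcal U$. For $u_0\in\mathcal U$ put
\[
h=h(a,u_0),\qquad b_0=a+\Pi h\in\N,\qquad G=\LL_a^*\Pi^\perp h\in\HS_s .
\]
Then $u_0=\J(b_0,G)$. The pair $(b_0,G)$ depends continuously on $u_0$, with values in $(X\cap E^1)\times\HS_s$.

\emph{Step 2. Definition of the flow.} Let $b$ be the global solution with data $b_0$, and set
\begin{equation}\label{flow}
\Phi_tu_0=\J\big(b(t),G_b(t)\big),\qquad t\in\R .
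\end{equation}
This is defined for all $t$, because $b(t)$ is real and $\|G_b(t)\|<1/2$. By Lemmas \ref{smooth} and \ref{cont} and Proposition \ref{dress}, it gives a continuous map $\mathcal U\to C([-T,T];X)$.

\emph{Step 3. Agreement with classical solutions.} Let $u_0\in\N\cap\mathcal U$, and let $u$ be the classical solution. The projection $\Pi$ commutes with translations, and
\[
\LL^*_{\tau_\varepsilon a}\tau_\varepsilon w=\tau_\varepsilon(\LL_a^*w)\tau_{-\varepsilon}.
\]
By \eqref{equiv} and the uniqueness in Step 1, $\tau_\varepsilon h=h(\tau_\varepsilon a,\tau_\varepsilon u_0)$ for small $\varepsilon$. The right side is $C^1$ in $\varepsilon$, since $a,u_0\in\N$. Hence $\tau_\varepsilon G\tau_{-\varepsilon}=\LL^*_{\tau_\varepsilon a}\Pi^\perp\tau_\varepsilon h$ is $C^1$ in $\HS$. In other words, $[\partial_x,G]\in\HS$.

Choose $G_n=Q_nG_nQ_n\in\HS_s$ of finite rank with $\|G_n-Q_nGQ_n\|\le n^{-2}$. Then $G_n\to G$ and $[\partial_x,G_n]\to[\partial_x,G]$ in $\HS$. For large $n$ let $\tilde u_n(t)=\J(b(t),(G_n)_b(t))$. Differentiating \eqref{equiv} gives
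\[
\partial_x\tilde u_n(0)=\J'(b_0,G_n)\big(\partial_xb_0,[\partial_x,G_n]\big).
\]
So $\tilde u_n(0)\to u_0$ and $\partial_x\tilde u_n(0)\to\partial_xu_0$ in $X$. As $\|f\|_{L^2}^2\le\|f\|_X\|\partial_xf\|_X$, the data converge in $L^2$. Lemma \ref{darboux} yields $\tilde u_n(t)\to u(t)$ in $L^2$. On the other hand, $\tilde u_n(t)\to\Phi_tu_0$ in $X$. Therefore $\Phi_tu_0=u(t)$, and the extension is constructed.

The group law holds on the invariant set $\N$, hence on $X$ by continuity.

\emph{Step 4. Data in $X\cap L^2$.} Classical solutions conserve the $L^2$ norm. Approximating $u_0$ in $X\cap L^2$ by elements of $\N$, we get $\|\Phi_tu_0\|_{L^2}\le\|u_0\|_{L^2}$. Applying this to $\Phi_{-t}$ gives equality.

If $t_n\to t$ and $u_{0,n}\to u_0$ in $X\cap L^2$, then $\Phi_{t_n}u_{0,n}\to\Phi_tu_0$ in $X$, and the $L^2$ norms converge. Hence the convergence holds in $L^2$. In particular, $\Phi_tu_0$ is a limit of classical solutions in $C([-T,T];L^2)$, so it satisfies \eqref{KPd} in the sense of distributions. \qed

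\section{Proof of Theorem \ref{small}}\label{S5}

\emph{Step 1. Proof of {\rm (i)}.} Since $2^{-1/2}\LL_0$ is unitary, the argument of Section \ref{S4} applies with $u_*=a=0$ and $\Pi=0$. Thus $G\mapsto u_0=\J(0,G)$ is an analytic diffeomorphism between neighbourhoods of $0$ in $\HS_s$ and $X$. Formula \eqref{flow} becomes
\begin{equation}\label{explicit}
\Phi_tu_0=\J(0,G(t)),\qquad G(t)=e^{-4t\partial_x^3}Ge^{4t\partial_x^3}.
\end{equation}
In the coordinates \eqref{coord} we have $4(k^3-k'^3)=\omega(\xi,\eta)$. Hence $\LL_0G(t)=S(t)\LL_0G$, and
\begin{equation}\label{profile}
S(-t)\Phi_tu_0=\LL_0G+\mathcal R_t(G),\qquad\mathcal R_t(0)=0 .
\end{equation}
By \eqref{quadr} and Cauchy's estimates, $\mathcal R_t$ has Lipschitz constant $O(\delta)$ on $\{\|G\|\lesssim\delta\}$, uniformly in $t$. This gives the bound in (i). The map $G\mapsto G(\cdot)$ is linear and isometric into $C_b(\R;\HS)$, and $\J(0,\cdot)$ is holomorphic and bounded on a ball. This gives the analyticity.

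For (ii) it suffices to show that \eqref{profile} converges in $X$ as $t\to\pm\infty$. The limit maps $u_0\mapsto u_\pm$ are then perturbations of the identity which fix $0$, with Lipschitz constant $O(\delta)$, and the remaining assertions follow. We treat $t\to+\infty$, the other case being the same. By the uniform Lipschitz bound, we may assume that $G=\sum_jc_jf_j\otimes\bar f_j$ is a finite sum with orthonormal $f_j$ and $\hat f_j\in C_c^\infty$. Then $\Phi_tu_0=2\partial_x\varrho$, where $\varrho$ is given by \eqref{finite} with
\[
\psi_j=e^{i(4tD^3-yD^2)}f_j .
\]
We must show that $S(-t)|D|^{1/2}\varrho$ converges in $L^2(\R^2)$.

\emph{Step 2. Moving the half derivative.} For a bounded function $m$ on $\R$ with $m'\in L^2$,
\begin{equation}\label{comm}
\|[|D|^{1/2},m]\|_{\op}\lesssim\|m'\|_{L^2}.
\end{equation}
Indeed, the kernel in Fourier variables is bounded by $|\widehat{m'}(\xi-\xi')|(|\xi|^{1/2}+|\xi'|^{1/2})^{-1}$. Its block $|\xi|\sim\lambda$, $|\xi'|\sim\mu$ has Hilbert--Schmidt norm $\lesssim\|m'\|_{L^2}\min(\lambda/\mu,\mu/\lambda)^{1/2}$, and Schur's test applies.

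Let $d(t,y)=\max_j\|\psi_j\|_{L^\infty_x}$. By van der Corput's lemma, $d\lesssim t^{-1/3}$ for all $y$, and $d\lesssim|y|^{-1/2}$ for $|y|\ge Ct$. Hence $\int d^4\,dy\lesssim t^{-1/3}$. Both $\|\partial_xM_{jk}\|_{L^2_x}$ and $\|\psi_j\bar\psi_k\|_{L^2_x}$ are $O(d)$. So \eqref{comm} gives
\begin{equation}\label{reduce}
|D|^{1/2}\varrho=\sum_{j,k}M_{jk}\,S(t)w_{jk}+O_{L^2}(t^{-1/6}),\qquad w_{jk}=|D|^{1/2}(\psi_j\bar\psi_k)\big|_{t=0}.
\end{equation}
Here $w_{jk}\in L^2(\R^2)$ by \eqref{iso}.

\emph{Step 3. Asymptotic velocities.} We use the following standard fact, in one or two dimensions. Let $\phi$ be real and $C^1$ on an open set of full measure. Let $m_t$ be uniformly bounded functions which converge locally uniformly to a continuous function $m$. Then
\begin{equation}\label{velocity}
e^{-it\phi(D)}\,m_t(\cdot/t)\,e^{it\phi(D)}\to m(-\nabla\phi(D))\qquad\text{strongly on }L^2 .
\end{equation}
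For $m_t(X)=e^{i\alpha\cdot X}$ this follows from dominated convergence on the Fourier side. It then holds for $m_t=m\in C_0$ by approximation. This implies tightness of the rescaled densities, and the general case follows.

Apply \eqref{velocity} with $\phi(k)=4k^3-\theta k^2$. The same proof allows $\theta$ to vary along a convergent sequence. The level sets of $\phi'$ have measure zero, so indicator functions of half-lines are admissible as well. We obtain, locally uniformly in $(\alpha,\theta)$,
\[
\Gamma_{jk}(t,x=t\alpha,y=t\theta)\to\int_{\{\zeta:\ 2\theta\zeta-12\zeta^2<\alpha\}}\overline{\hat f_j(\zeta)}\,\hat f_k(\zeta)\,d\zeta .
\]
The limit is continuous in $(\alpha,\theta)$. Consequently the bounded functions $M_{jk}(t,t\alpha,t\theta)$ converge locally uniformly to continuous functions $M^\infty_{jk}(\alpha,\theta)$. Now \eqref{reduce} and \eqref{velocity} with $\phi=\omega$ show that
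\[
S(-t)|D|^{1/2}\varrho\to\sum_{j,k}M_{jk}^\infty(-\nabla\omega(D))\,w_{jk}\qquad\text{in }L^2(\R^2).
\]
This finishes the proof. \qed

\begin{thebibliography}{99}
\footnotesize

\bibitem{Bo} J. Bourgain, On the Cauchy problem for the Kadomtsev--Petviashvili equation, Geom. Funct. Anal., {\bf 3} (1993), 315--341.

\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal., {\bf 179} (2001), 409--425.

\bibitem{CIKS} J. Colliander, A. D. Ionescu, C. E. Kenig and G. Staffilani, Weighted low-regularity solutions of the KP-I initial-value problem, Discrete Contin. Dyn. Syst., {\bf 20} (2008), 219--258.

\bibitem{Da} A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, Appl. Math. Res. Express (2007), Art. ID abm009.

\bibitem{DLP} S. Donmazov, J. Liu and P. Perry, Large-time asymptotics for the Kadomtsev--Petviashvili I equation, Preprint.

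\bibitem{FS} A. S. Fokas and L.-Y. Sung, The Cauchy problem for the Kadomtsev--Petviashvili-I equation without the zero mass constraint, Math. Proc. Cambridge Philos. Soc., {\bf 125} (1999), 113--138.

\bibitem{GM} Z. Guo and L. Molinet, On the well-posedness of the KP-I equation, Preprint (2024).

\bibitem{GPW} Z. Guo, L. Peng and B. Wang, On the local regularity of the KP-I equation in anisotropic Sobolev space, J. Math. Pures Appl., {\bf 94} (2010), 414--432.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, {\bf 26} (2009), 917--941.

\bibitem{Ha1} S. Hadama, Well-posedness in $L^2$ for nonlocal NLS in the full subcritical range of symbol growth, arXiv:2603.28055.

\bibitem{Ha2} S. Hadama, Small-data $L^2$ theory for the intermediate NLS and the Calogero--Moser derivative NLS, arXiv:2608.01138.

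\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim and D. Tataru, The lifespan of small data solutions to the KP-I, Int. Math. Res. Not. (2017), 1--28.

\bibitem{HN} N. Hayashi and P. I. Naumkin, Large time asymptotics for the Kadomtsev--Petviashvili equation, Comm. Math. Phys., {\bf 332} (2014), 505--533.

\bibitem{IKT} A. D. Ionescu, C. E. Kenig and D. Tataru, Global well-posedness of the KP-I initial-value problem in the energy space, Invent. Math., {\bf 173} (2008), 265--304.

\bibitem{KeTa} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math., {\bf 120} (1998), 955--980.

\bibitem{Ke} C. E. Kenig, On the local and global well-posedness theory for the KP-I equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, {\bf 21} (2004), 827--838.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Small solutions to nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, {\bf 10} (1993), 255--288.

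\bibitem{KV} R. Killip and M. Visan, KdV is well-posed in $H^{-1}$, Ann. of Math., {\bf 190} (2019), 249--305.

\bibitem{KT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math., {\bf 58} (2005), 217--284.

\bibitem{KTz} H. Koch and N. Tzvetkov, On finite energy solutions of the KP-I equation, Math. Z., {\bf 258} (2008), 55--68.

\bibitem{LP} F. Linares and G. Ponce, On the Davey--Stewartson systems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, {\bf 10} (1993), 523--548.

\bibitem{Ly} T. Lyons, Differential equations driven by rough signals, Rev. Mat. Iberoamericana, {\bf 14} (1998), 215--310.

\bibitem{Ma} S. V. Manakov, The inverse scattering transform for the time-dependent Schr\"odinger equation and Kadomtsev--Petviashvili equation, Physica D, {\bf 3} (1981), 420--427.

\bibitem{MS} V. B. Matveev and M. A. Salle, Darboux Transformations and Solitons, Springer--Verlag, 1991.

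\bibitem{MST1} L. Molinet, J.-C. Saut and N. Tzvetkov, Well-posedness and ill-posedness results for the Kadomtsev--Petviashvili-I equation, Duke Math. J., {\bf 115} (2002), 353--384.

\bibitem{MST2} L. Molinet, J.-C. Saut and N. Tzvetkov, Global well-posedness for the KP-I equation, Math. Ann., {\bf 324} (2002), 255--275.

\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on, Invent. Math., {\bf 220} (2020), 395--451.

\bibitem{OT} T. Ozawa and Y. Tsutsumi, Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations, Differential Integral Equations, {\bf 11} (1998), 201--222.

\bibitem{Wa} B. Wang, Global well posedness and scattering for the elliptic and non-elliptic derivative nonlinear Schr\"odinger equations with small data, arXiv preprint, March 2008.

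\bibitem{ZS} V. E. Zakharov and A. B. Shabat, A scheme for integrating the nonlinear equations of mathematical physics by the method of the inverse scattering problem. I, Funct. Anal. Appl., {\bf 8} (1974), 226--235.

\bibitem{Zh} X. Zhou, Inverse scattering transform for the time dependent Schr\"odinger equation with applications to the KPI equation, Comm. Math. Phys., {\bf 128} (1990), 551--564.

\end{thebibliography}
\end{document}
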